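\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\V}{\mathbf{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DA}{\mathbf{DA}}
\newcommand{\Sol}{\mathbf{G}_{\mathrm{sol}}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\title{Modular quantifiers, prosolvable closures and extensions of partial bijections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
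\maketitle

\begin{abstract}
We prove that a family of partial bijections of a finite set extends to a solvable group of permutations of a larger finite set if, and only if, every permutation group that the family induces on a subset is solvable. The same holds for groups of odd order, and for every extension-closed pseudovariety of finite groups which involves at least two primes.

It follows that the prosolvable closure of a finitely generated subgroup of a free group is computable, which solves a problem of Margolis, Sapir and Weil. It also follows that finite tournaments have the extension property for partial automorphisms, which solves a problem of Herwig and Lascar. In logic on words, we obtain the decidability of separation by sentences with modular quantifiers, and of definability in two-variable logic with ordinary and modular quantifiers.
\end{abstract}

\section{Introduction}\label{s:intro}
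A \emph{pseudovariety} of groups is a non-empty class of finite groups closed under subgroups, quotients and finite direct products. It is \emph{extension-closed} if it contains $G$ whenever it contains a normal subgroup $N$ of $G$ and the quotient $G/N$. A pseudovariety $\V$ endows every free group with the \emph{pro-$\V$ topology}, the coarsest topology for which all homomorphisms into members of $\V$ are continuous. For non-trivial extension-closed $\V$, recognising the closed finitely generated subgroups amounts to the following combinatorial problem \cite{MSW}. Given partial bijections $f_1,\ldots,f_r$ of a finite set $X$, can they be extended to permutations of a larger finite set which generate a group in $\V$?

There is an evident obstruction. For each subset $J\subseteq X$, those composites of the $f_i$ and their inverses which permute $J$ induce a group of permutations of $J$, and this group must belong to $\V$. Our main result, Theorem \ref{t:main}, states that \emph{there is no other obstruction}, provided $\V$ is extension-closed and contains cyclic groups of two distinct prime orders. The only extension-closed pseudovarieties left out are the trivial one and those of $p$-groups, and for these the statement is false (Example \ref{ex:p-groups}).

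We came to this question from logic on words, where counting the witnesses of a formula in a finite semiring defines a quantifier. Reggio \cite{Reggio} identified the free profinite semimodules over a finite semiring with algebras of measures, and this underlies the description by Gehrke, Petri\c{s}an and Reggio \cite{GPR} of the effect of one layer of such quantifiers. One would like to know what can be expressed with arbitrarily many layers. For the rings $\Z/n$, that is for the \emph{modular quantifiers}, the definable languages are those recognised by finite solvable groups \cite{STT}, so the limit of all the layers is the prosolvable topology. What has been missing is a way to compute in this topology. For instance, Straubing and Th\'erien \cite{ST} characterised algebraically the languages definable with two variables using ordinary and modular quantifiers, and derived an algorithm when all the moduli equal a fixed prime. We show that definability is decidable with no restriction on the moduli, and that so is separation by modular sentences (Theorem \ref{t:logic}).

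Our result also settles two problems which arose outside logic on words. The first concerns closures. By a theorem of Hall \cite{Hall}, all finitely generated subgroups of a free group are closed in the profinite topology. Ribes and Zalesskii \cite{RZ} showed how to compute pro-$p$ closures. Margolis, Sapir and Weil \cite{MSW} computed pronilpotent closures and left the prosolvable case open; more recently, Marion, Silva and Tracey \cite{MST} showed that density is decidable for supersolvable groups. Theorem \ref{t:closed} computes the prosolvable closure.

The second problem comes from model theory. Hrushovski \cite{Hrushovski} proved that every finite graph embeds in a finite graph in which all its partial automorphisms extend to automorphisms. Herwig and Lascar \cite{HL} asked whether the same is true of tournaments. They showed that this holds precisely if every finitely generated subgroup of a free group which is closed under square roots is closed in the topology given by the groups of odd order. Huang, Pawliuk, Sabok and Wise \cite{HPSW} extended the question to other sets of primes, answered it negatively for a single prime, and proved special cases. To our knowledge, the original question has remained open. We answer it affirmatively, for every set of at least two primes (Corollary \ref{c:roots} and Theorem \ref{t:tournaments}).

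\medskip
We work with immersions of finite graphs, following Stallings \cite{Stallings}. Section \ref{s:covers} collects the basic facts. It includes a cancellation argument for the $\Z/q$-valued measure attached to a path, which is familiar from proofs of the Ribes--Zalesskii product theorem, see \cite{AS}.

Section \ref{s:malnormal} treats the case which corresponds to malnormal subgroups. We start from an extension by an arbitrary finite group and, by a coupling of random walks, imitate it by a $q$-group. The imitation makes errors, but they are confined deep inside a forest. We then correct the errors one at a time along the branches of this forest. The correction is the only step which needs a second prime.

In Section \ref{s:main} we reduce the general case to the malnormal one. The idea of passing to quotients in order to remove the intersections of a subgroup with its conjugates, within an induction along splittings, is borrowed from Agol, Groves and Manning \cite{AGM} and Wise \cite{Wise}. We need none of their results, and the proof of the main theorem uses only elementary covering theory. The applications are derived in Section \ref{s:applications}.

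\section{Immersions, covers and measures}\label{s:covers}
Throughout the paper, $\V$ is an extension-closed pseudovariety of groups which contains $\Z/p$ and $\Z/q$ for two fixed distinct primes $p$ and $q$. Thus $\V$ contains all finite $p$-groups and $q$-groups, and it is closed under wreath products.

\subsection{Pure and extendable immersions}
Graphs are finite and directed, they may have loops and multiple edges, and they need not be connected. We write $E(Y)$ for the set of edges of a graph $Y$, and $\iota e$, $\tau e$ for the initial and terminal vertices of an edge $e$. A \emph{path} may traverse edges in either direction. It is \emph{reduced} if it never traverses an edge and then immediately retraces it.

A graph morphism $\Gamma\to Y$ is an \emph{immersion} if distinct edges with the same initial vertex, or with the same terminal vertex, have distinct images. We refer to the vertices of $\Gamma$ as \emph{points}, and write $\Gamma_y$ for the \emph{fibre} over a vertex $y$ of $Y$. A path $\gamma$ in $Y$ has at most one lift starting at a given point $u$. If this lift exists and ends at $u'$, we say that $\gamma$ \emph{carries} $u$ to $u'$. In this way, each path induces a partial bijection between two fibres. A \emph{cover} is a surjective immersion for which all these partial bijections are total.

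\begin{definition}\label{d:pure}
Let $\Gamma\to Y$ be an immersion, and $J\subseteq\Gamma_y$. The \emph{holonomy group} of $J$ is the group of permutations of $J$ induced by those closed paths at $y$ which carry every point of $J$ to a point of $J$. The immersion is \emph{pure} if all its holonomy groups belong to $\V$. A \emph{$\V$-cover} is a pure cover. The immersion is \emph{extendable} if $\Gamma$ embeds, over $Y$, into a $\V$-cover of $Y$.
\end{definition}

For a cover, the holonomy group of a whole fibre is the usual monodromy group. If $\Gamma$ is a subgraph of a cover, then its holonomy groups are quotients of subgroups of the monodromy groups. Hence a cover is a $\V$-cover as soon as its monodromy groups lie in $\V$, and \emph{every extendable immersion is pure}.

\begin{example}\label{ex:rose}
Let $Y$ have one vertex and $r$ loops. An immersion into $Y$ is the same thing as a finite set $X$ with $r$ partial bijections. It is extendable if, and only if, these extend to permutations of a finite superset of $X$ which generate a group in $\V$.
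\end{example}

\begin{example}\label{ex:p-groups}
The assumption on the two primes cannot be dropped. On the set $\{1,2,3\}$, consider the partial bijections
\[
f\colon 1\mapsto 1,\ 2\mapsto 3 \qquad\text{and}\qquad g\colon 1\mapsto 2,\ 2\mapsto 3.
\]
They preserve the order, so all the holonomy groups are trivial. Suppose they extend to generators of a finite $p$-group. The orbit of $1$ is not a singleton, so it admits an equivariant surjection $d$ onto $\Z/p$, on which the group acts transitively by translations. Since $f$ fixes $1$, it acts trivially on $\Z/p$, and so $d(2)=d(3)$. But then $g$ acts trivially as well, a contradiction.
\end{example}

Suppose a group $S\in\V$ acts on a non-empty finite set $A$, and let $s\colon E(Y)\to S$ be a function. We obtain a $\V$-cover $Y\times_s A$ whose points are the pairs $(y,a)$, with an edge from $(\iota e,a)$ to $(\tau e,s_e a)$ for all $e\in E(Y)$ and $a\in A$. Choosing a spanning tree shows that every $\V$-cover of a connected graph has this form. A morphism $\Gamma\to Y\times_s A$ over $Y$ is given by a function $\phi$ from the points of $\Gamma$ to $A$ such that
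\begin{equation}\label{eq:labelling}
\phi(u')=s_e\,\phi(u)\quad\text{whenever the edge $e$, traversed forwards, carries $u$ to $u'$.}
\end{equation}
We call such a pair $(s,\phi)$ a \emph{labelling}. Thus $\Gamma$ is extendable precisely when it has a labelling which is injective on every fibre. (If $Y$ is disconnected, take the product of the groups needed for its components.)

The following standard facts will be used freely.
\begin{enumerate}
\item[(C1)] Disjoint unions, fibre products and composites of $\V$-covers are $\V$-covers. For composites, this uses closure under wreath products.
\item[(C2)] Every $\V$-cover of a connected subgraph of $Y$ is the restriction of a $\V$-cover of $Y$. Indeed, set $s_e=1$ on the remaining edges.
\item[(C3)] Given finitely many $\V$-covers of a connected graph, there is a connected regular $\V$-cover which maps to each of them, and whose closed paths act trivially on each of them. It corresponds to the intersection of the kernels of the monodromy actions.
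\end{enumerate}

To \emph{pass to} a cover $Y'$ of $Y$ means to replace $\Gamma\to Y$ by its pullback $\Gamma\times_Y Y'\to Y'$, and each subgraph of $Y$ under consideration by its preimage. For a subgraph $B\subseteq Y$, we write $\Gamma|B$ for the preimage of $B$ in $\Gamma$.

\begin{definition}
An immersion $\Gamma\to Y$ is \emph{split over} a subgraph $B$ if no closed path in $B$ carries a point to a different point. Equivalently, each component of $\Gamma|B$ is mapped isomorphically onto its image. The immersion is \emph{split} if it is split over $Y$.
\end{definition}
This property is inherited by subgraphs of $B$, and it is preserved by pullback along any morphism into $Y$.

\begin{lemma}\label{l:basic}
Let $\Gamma\to Y$ be an immersion.
\begin{enumerate}
\item The following are equivalent: $\Gamma$ is extendable; $\Gamma$ becomes split after passing to some $\V$-cover; $\Gamma$ becomes extendable after passing to some $\V$-cover.
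\item If $\Gamma|B\to B$ is extendable, then $\Gamma$ becomes split over $B$ after passing to some $\V$-cover of $Y$.
\item If $\Gamma$ is extendable and $\Delta\to\Gamma$ is a $\V$-cover, then $\Delta\to Y$ is extendable.
\end{enumerate}
\end{lemma}
\begin{proof}
For item 1, we may assume that $Y$ is connected. An extendable immersion becomes split by (C3). Conversely, suppose $\Gamma'=\Gamma\times_Y Y'$ is split. By (C3), we may take $Y'$ connected and regular, with deck group $D\in\V$. The group $D$ acts on $\Gamma'$ with quotient $\Gamma$, and it acts on the set $A$ of components of $\Gamma'$. The natural morphism $\Gamma'\to Y'\times A$ is injective and equivariant. Hence $\Gamma$ embeds into the $\V$-cover $(Y'\times A)/D$. So the first two conditions are equivalent, and their equivalence with the third follows by composing covers.

For item 2, apply item 1 over each component of $B$, extend the resulting covers to $Y$ by (C2), and take their fibre product.

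For item 3, we may assume that $\Gamma$ is connected, since disjoint unions of extendable immersions are extendable. Regard $\Gamma$ as a subgraph of a $\V$-cover $Y'$. By (C2), $\Delta$ embeds into a $\V$-cover of $Y'$, which is a $\V$-cover of $Y$ by (C1).
\end{proof}

\subsection{The measure of a path}
A path $\gamma$ in $Y$ determines a $\Z/q$-valued measure $\mu_\gamma$ on the finite set $E(Y)$. The mass of an edge is the number of its forward traversals minus the number of its backward traversals, modulo $q$. If $\gamma$ leads from $x$ to $y$, then
\begin{equation}\label{eq:flow}
\text{$x$ and $y$ are joined by a path all of whose edges have non-zero mass.}
\end{equation}
Indeed, let $W$ be the set of vertices which can be reached from $x$ along such edges. If $y\notin W$, the net mass leaving $W$ is $1$, although every edge between $W$ and its complement has mass $0$.

The \emph{measure cover} of $Y$ is the $\V$-cover
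\[
\wt{Y}=Y\times_s(\Z/q)^{E(Y)},
\]
where $s_e$ adds a unit mass at $e$. Its components are the usual mod $q$ homology covers. In logical terms, it records one layer of quantifiers counting modulo $q$. Two paths in $\wt Y$ with the same initial vertex have the same terminal vertex if, and only if, their projections have the same terminal vertex and the same measure.

Note that $\wt Y$ has no loops. Further, a shortest cycle of $Y$ has non-zero measure, so it does not lift to a cycle. Iterating the construction therefore yields $\V$-covers of arbitrarily large girth.

\begin{lemma}\label{l:cancellation}
Let $C,C'$ be subgraphs of $Y$. Suppose two vertices $x,y$ of $\wt Y$ are joined by a path which projects into $C$, and by a path which projects into $C'$. Then the images of $x$ and $y$ are joined by a path in $C\cap C'$. If $C\cap C'$ has no edges, then $x=y$.
\end{lemma}
\begin{proof}
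The two projected paths have the same measure, which is therefore supported on the edges of $C\cap C'$. The first claim follows from \eqref{eq:flow}. If $C\cap C'$ has no edges, then the projected paths are closed and have measure zero, whence $x=y$.
\end{proof}

We write $\wt\Gamma$ for the pullback of $\Gamma$ to $\wt Y$, and $\wt B$ for the preimage in $\wt Y$ of a subgraph $B$.

\begin{lemma}\label{l:pairs}
Suppose $\Gamma$ is split over $B$. Let $u,u'$ be points in a fibre of $\wt\Gamma$, and let $w,w'$ be points in a second fibre. If $u$ is joined to $w$, and $u'$ to $w'$, within $\wt\Gamma|\wt B$, then a single path in $B$ carries the images of $u,u'$ in $\Gamma$ to the images of $w,w'$, respectively.
\end{lemma}
\begin{proof}
The components of $\Gamma|B$ containing the images of $u$ and $u'$ are mapped isomorphically onto subgraphs $C$ and $C'$ of $B$. The path in $C\cap C'$ provided by Lemma \ref{l:cancellation} lifts to both components, with the required endpoints.
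\end{proof}

\begin{lemma}\label{l:union}
Suppose $\Gamma$ is split over $B_1$ and over $B_2$. If $C_1\subseteq\wt B_1$ and $C_2\subseteq\wt B_2$ are connected subgraphs, then $\wt\Gamma$ is split over $C_1\cup C_2$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a path in $\wt\Gamma|(C_1\cup C_2)$ whose endpoints lie over the same vertex. By symmetry, we may assume that this vertex is in $C_1$. Consider a maximal subpath $\delta$ of $\gamma$ whose edges do not lie over $C_1$. It lies over $C_2$, and its endpoints lie over vertices of $C_1$. The image of $\delta$ in $\Gamma$ is contained in a component $\Pi$ of $\Gamma|B_2$, which is mapped isomorphically onto a subgraph $C$ of $Y$.

Since $C_1$ is connected, Lemma \ref{l:cancellation} applies to $C$ and $B_1$. Lifting the resulting path to $\Pi$, we see that the images of the endpoints of $\delta$ are joined within $\Gamma|B_1$. As this holds for every $\delta$, the images of the endpoints of $\gamma$ are joined within $\Gamma|B_1$. They lie in the same fibre, so they coincide. Hence $\gamma$ is closed.
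\end{proof}

\section{The case of malnormal immersions}\label{s:malnormal}
\begin{definition}
An immersion $\Gamma\to Y$ is \emph{malnormal} if, for some $L\geq 1$, every reduced path of length $L$ in $Y$ has at most one lift to $\Gamma$.
\end{definition}
For the Stallings graph of a subgroup of a free group, this is the usual notion of malnormality. In this section we prove that malnormal immersions are extendable. We begin by showing that an arbitrary finite cover can be trivialised by a $\V$-cover, apart from errors which lie deep inside a forest.

\begin{lemma}\label{l:forest}
Let $G$ be any finite group, $h\colon E(Y)\to G$ a function, and $R\geq 1$. There are a $\V$-cover $Y'$ of $Y$, a function $\sigma$ from the vertices of $Y'$ to $G$, and a forest $\Phi\subseteq Y'$ containing all the vertices, with the following property. Call an edge $e'$ of $Y'$, lying over $e$, \emph{good} if $\sigma(\tau e')=h_e\,\sigma(\iota e')$, and \emph{bad} otherwise. Then every endpoint of an edge outside $\Phi$ is at distance at least $R$ from every endpoint of a bad edge.
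\end{lemma}
\begin{proof}
Fix a power $M>1$ of $q$ with $M\geq|G|$, and a surjective function $g\colon\Z/M\to G$. Choose an integer $T$ such that
\begin{equation}\label{eq:T}
M(1-1/M)^T<1,
\end{equation}
and put $\rho=(2R+2)T$. After passing to an iterated measure cover, we may assume that $Y$ has no cycles of length at most $2\rho$.

Let $\Omega=(\Z/M)^n$, with $n$ to be chosen later. The permutations $\omega\mapsto\omega'$ of $\Omega$ for which each difference $\omega'_i-\omega_i$ depends only on $\omega_1,\ldots,\omega_{i-1}$ form a $q$-group, namely an iterated wreath product of copies of $\Z/M$. Independently for each edge $e$ of $Y$, we choose a random element $\pi_e$ of this group. Pick $r_1,\ldots,r_n\in\Z/M$ uniformly and independently, and define $\omega'=\pi_e\omega$ recursively by
\[
\omega'_i=\begin{cases}
\omega_i & \text{if } g(\omega'_1)\cdots g(\omega'_{i-1})=h_e\,g(\omega_1)\cdots g(\omega_{i-1}),\\
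\omega_i+r_i & \text{otherwise.}
\end{cases}
\]
Set $Y'=Y\times_\pi\Omega$ and $\sigma(y,\omega)=g(\omega_1)\cdots g(\omega_n)$.

Once the two products in the recursion agree, they agree at all later stages, and the lift of $e$ from $\omega$ to $\omega'$ is good. Fix $\omega$. As long as the products disagree, the next coordinate $\omega'_i$ is uniformly distributed given the earlier choices. Since $g$ is surjective, it makes them agree with probability at least $1/M$. So the lift of $e$ with a prescribed initial vertex is bad with probability at most $(1-1/M)^n$. The same bound holds for a prescribed terminal vertex, because $\omega$ is computed from $\omega'$ by the same recursion with $-r_i$ in place of $r_i$.

Now fix a subtree of $Y$, a vertex of $Y'$ above one of its vertices, and $T$ of its edges. Construct the lift of the subtree outwards from the given vertex. Each edge uses a permutation independent of those used before, so the $T$ chosen edges all have bad lifts with probability at most $(1-1/M)^{nT}$. The number of possible data is at most $cM^n$, where $c$ depends only on $Y$. By \eqref{eq:T}, for $n$ large enough the permutations $\pi_e$ can be chosen so that \emph{no lift of a subtree of $Y$ contains $T$ bad edges}.

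Let $\Phi$ consist of all the vertices of $Y'$, and of the edges having an endpoint at distance less than $R$ from an endpoint of a bad edge. It remains to see that $\Phi$ is a forest. If not, it contains a reduced path of length $\rho$, with vertices $x_0,\ldots,x_\rho$. The union of the paths of length at most $\rho$ starting at $x_0$ is a lift of a subtree of $Y$, by the assumption on the girth. Each of the $T$ vertices $x_{(2R+2)i}$, for $0\leq i<T$, is within distance $R$ of an endpoint of a bad edge. These bad edges, and the paths leading to them, lie in the lifted tree. The edges are pairwise distinct because the chosen vertices are at distance at least $2R+2$ from one another in that tree. This is a contradiction.
\end{proof}

The next proof corrects the errors. Labels will be vectors with many coordinates. A wrong coordinate is first moved to a position where all the other points of the fibre have one and the same value, and it is then corrected by an affine map fixing that value.

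\begin{theorem}\label{t:malnormal}
Every malnormal immersion $\Gamma\to Y$ is extendable.
\end{theorem}
\begin{proof}
We may assume that $Y$ is connected. Let $L$ be as in the definition of malnormality.

\emph{An unrestricted extension.}
For each point of $\Gamma$ and each missing lift of an edge at that point, attach such a lift, with a new point as its other endpoint. Perform this operation $L$ times. Then add points so that all the fibres have the same non-zero size, and extend the partial bijections to bijections. This embeds $\Gamma$ into a finite cover, in general not a $\V$-cover. In this cover, a reduced path of length at most $L$ with both endpoints in $\Gamma$ lies in $\Gamma$. Indeed, a reduced path which leaves $\Gamma$ moves outwards along the attached trees for $L$ steps.

Identify all the fibres of this cover with a set $\Lambda$. Each edge $e$ then gives a permutation $h_e$ of $\Lambda$, and each point $u$ of $\Gamma$ gives an element $\ell(u)\in\Lambda$.

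\emph{The group.}
Let $K$ be a finite field of characteristic $p$ with an element $\zeta$ of multiplicative order $q$. The maps $t\mapsto\zeta^it+k$, for $i\in\Z$ and $k\in K$, form a group $P\in\V$ of permutations of $K$. For all $k,k'\in K$, the map $t\mapsto\zeta(t-k)+k'$ shows that
\begin{equation}\label{eq:fixed-point}
\text{some element of $P$ sends $k$ to $k'$ and has a fixed point.}
\end{equation}
Put $Z=K^\Lambda$ and $A=K^Z$. The wreath product $S=P\wr Z$ belongs to $\V$ and acts on $A$. Its base group applies an element of $P$ to each coordinate separately, and the additive group $Z$ permutes the coordinates by translation.

\emph{An approximate labelling.}
Apply Lemma \ref{l:forest} to $h\colon E(Y)\to\mathrm{Sym}(\Lambda)$ and
\[
R=L+(L+1)|Z|.
\]
Let $\Gamma'$ be the pullback of $\Gamma$ to the resulting cover $Y'$. For a point $u=(u_0,y)$ of $\Gamma'$, define
\[
\lambda(u)=\sigma(y)^{-1}\ell(u_0)\in\Lambda,\qquad \beta(u)=\big(z\mapsto z(\lambda(u))\big)\in A.
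\]
Both $\lambda$ and $\beta$ are injective on fibres and constant along the lifts of good edges. Moreover:
\begin{quote}
$(*)$ \ Let $\gamma$ be a reduced path of $L$ good edges from $y$ to $y'$. If $u\in\Gamma'_y$ and $u'\in\Gamma'_{y'}$ satisfy $\lambda(u)=\lambda(u')$, then $\gamma$ carries $u$ to $u'$.
\end{quote}
Indeed, the equality $\lambda(u)=\lambda(u')$ says that, in the unrestricted cover, the projection of $\gamma$ carries the image of $u$ to the image of $u'$. This lift is reduced and has both endpoints in $\Gamma$, so it lies in $\Gamma$.

\emph{The correction.}
Choose a root in each component of $\Phi$. We construct a labelling $(s,\phi)$ of $\Gamma'$, with group $S$, such that $\phi=\beta$ over the roots. On the edges outside $\Phi$ we put $s_e=1$. Within $\Phi$, we proceed away from the roots. Suppose $\phi$ is defined over $y$, and $e$ leads from $y$ to its child $y'$. We choose some $t\in S$, which we say is \emph{applied along} $e$, and put $\phi(u')=t\phi(u)$ whenever $e$ carries $u$ to $u'$. On the other points over $y'$ we put $\phi=\beta$. Setting $s_e=t$ or $s_e=t^{-1}$, according to the orientation of $e$, we obtain \eqref{eq:labelling} on all the edges of $\Phi$.

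A \emph{defect} over $y$ is a pair $(u,z)\in\Gamma'_y\times Z$ such that $\phi(u)(z)\neq\beta(u)(z)$. If the identity is applied along a good edge, then each defect is either carried along with its point or disappears, and no other defect arises.

The element applied along an edge will depend only on the path from the root up to and including that edge, so the choices for different branches are compatible. Along such a path, we apply the identity on every bad edge, and on the first $L$ edges of every maximal run of good edges. After these $L$ edges, each point with a defect is the endpoint of a lift of the same reduced path of length $L$. Hence \emph{at most one point has defects}.

The remainder of the run is divided into rounds of $L+1$ edges $e_1,\ldots,e_{L+1}$, the last round being possibly incomplete. We show how a complete round lowers the number of defects, unless it is zero, while keeping all the defects on a single point. If $e_1$ carries no point with a defect, apply the identity throughout the round; no defects remain. Otherwise, let $(v,z_0)$ be a defect at the start of the round, and let $C\subseteq\Lambda$ be the set of values of $\lambda$ on the points carried by $e_1$. Note that $\lambda(v)\in C$. By \eqref{eq:fixed-point}, there are $\alpha\in P$ and $c\in K$ such that
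\[
\alpha\big(\phi(v)(z_0)\big)=z_0(\lambda(v))\qquad\text{and}\qquad\alpha(c)=c.
\]
Let $z_1\in Z$ agree with $z_0$ on $C$, and take the value $c$ outside $C$. The round consists of three steps.
\begin{enumerate}
\item Along $e_1$, apply the translation sending $f\in A$ to $z\mapsto f(z+z_0-z_1)$. Since $z_0-z_1$ vanishes on $C$, this fixes $\beta(u)$ for every point $u$ carried by $e_1$. So the defects of $v$ are merely translated, and no others arise. The value $\phi(v)(z_0)$ now sits in coordinate $z_1$, where the correct value is $z_1(\lambda(v))=z_0(\lambda(v))$.
\item Along $e_2,\ldots,e_L$, apply the identity. If $e_1\cdots e_L$ does not carry $v$ to any point, then no defects remain, and we apply the identity along $e_{L+1}$ too.
\item Otherwise, $e_1\cdots e_L$ carries $v$ to a point $v'$, and this is its only lift. By $(*)$, every other point $u$ in the fibre of $v'$ satisfies $\lambda(u)\notin C$, and hence $\phi(u)(z_1)=\beta(u)(z_1)=c$. Along $e_{L+1}$, apply $\alpha$ in coordinate $z_1$ and the identity in the other coordinates. This removes the defect $(v',z_1)$ and changes no other value.
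\end{enumerate}
A point has at most $|Z|$ defects. Consequently, there are no defects after a run of $R$ or more good edges.

Let $y$ be an endpoint of an edge outside $\Phi$. The path in $\Phi$ from the root to $y$ either has no bad edges, or ends with at least $R$ good edges. In both cases, $\phi=\beta$ over $y$. Since the edges outside $\Phi$ are good, \eqref{eq:labelling} holds for them as well. Thus $(s,\phi)$ is a labelling.

\emph{Conclusion.}
Given a vertex $y_0$ of $Y$, carry out the construction with some vertex $y_0'$ above $y_0$ among the roots. Letting $S$ act on itself, we get a $\V$-cover $Y'\times_s S$ of $Y$. Suppose a closed path at $y_0$ acts trivially on this cover. Then it lifts to a closed path at $y_0'$ which preserves the values of $\phi$. As $\phi$ is injective over $y_0'$, the path carries no point of $\Gamma$ to a different point. Apply (C3) to these covers, one for each $y_0$. We obtain a $\V$-cover over which $\Gamma$ is split, and Lemma \ref{l:basic} completes the proof.
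\end{proof}

\section{The case of arbitrary immersions: the main result}\label{s:main}
For an immersion $\Gamma\to Y$, let $\Gamma^{(2)}\to Y$ be the immersion whose points are the ordered pairs of distinct points in a common fibre, and whose edges are the ordered pairs of distinct lifts of a common edge. This construction commutes with restriction to subgraphs and with passing to covers. Note that $\Gamma$ is malnormal precisely when $\Gamma^{(2)}$ is a forest. We shall strengthen Theorem \ref{t:malnormal} by showing that it suffices for $\Gamma^{(2)}$ to be extendable. Two gluing lemmas are needed.

\begin{lemma}\label{l:two-colours}
Let each edge of $Y$ be coloured red or blue. Suppose $\Gamma$ is split over the red subgraph and over the blue subgraph, and no point of $\Gamma^{(2)}$ is incident with edges of both colours. Then $\Gamma$ is extendable.
\end{lemma}
\begin{proof}
The red and blue subgraphs are understood to contain all the vertices. Let $Y_1=\wt Y$ and $Y_2=\wt{Y_1}$, and let $\Gamma_1,\Gamma_2$ be the pullbacks of $\Gamma$. The hypotheses hold for both of them.

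Let $u\neq u'$ be points of $\Gamma_2$ over a vertex $x$, and suppose $(u,u')$ is incident with no red edge. We claim that the fibre over $x$ is the only fibre which meets the red components of both $u$ and $u'$. Let $C,C'\subseteq Y_1$ be the images of the red components of $\Gamma_1$ which contain the projections of $u,u'$. If $C\cap C'$ had an edge, Lemma \ref{l:pairs} would yield a red path in $\Gamma^{(2)}$ from the projection of $(u,u')$ to an endpoint of a red edge. Then this projection, and hence $(u,u')$ itself, would be incident with a red edge. So $C\cap C'$ has no edges, and the claim follows from Lemma \ref{l:cancellation}. The same claim holds for blue.

Let $Y^\flat$ be the bipartite graph whose vertices are the red components and the blue components of $Y_2$. It has one edge for each vertex $y$ of $Y_2$, leading from the red component of $y$ to the blue component of $y$. Define $\Gamma^\flat$ from $\Gamma_2$ in the same way. The induced morphism $\Gamma^\flat\to Y^\flat$ is an immersion, because $\Gamma_2$ is split over each colour.

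This immersion is malnormal, with $L=3$. Indeed, suppose a reduced path of length $3$ has two distinct lifts. Their middle edges are distinct points $u,u'$ in one fibre of $\Gamma_2$. The two outer edges show that the red components of $u$ and $u'$ meet a second common fibre, and that so do their blue components. By the claim, $(u,u')$ is incident with edges of both colours, a contradiction.

By Theorem \ref{t:malnormal}, $\Gamma^\flat$ has a labelling $(s,\phi)$ which is injective on fibres. Label each point of $\Gamma_2$ by the value of $\phi$ at its red component. Assign the identity to each red edge, and $s_{y'}^{-1}s_y$ to each blue edge from $y$ to $y'$. This is a labelling of $\Gamma_2$. It is injective on fibres, since distinct points of a fibre have distinct red components. Hence $\Gamma_2$ is extendable, and so is $\Gamma$ by Lemma \ref{l:basic}.
\end{proof}

\begin{lemma}\label{l:two-edges}
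Let $a,b$ be distinct edges of $Y$. Suppose the restrictions of $\Gamma$ to $Y\setminus\{a\}$ and to $Y\setminus\{b\}$ are extendable, and no component of $\Gamma^{(2)}$ has edges over both $a$ and $b$. Then $\Gamma$ is extendable.
\end{lemma}
\begin{proof}
Colour $a$ and all its lifts red, and $b$ and all its lifts blue. Let $B$ be the subgraph consisting of all the vertices and the uncoloured edges. By Lemma \ref{l:basic}, after passing to a $\V$-cover we may assume that $\Gamma$ is split over the union of $B$ with the red edges, and over the union of $B$ with the blue edges. It remains true that no component of $\Gamma^{(2)}$ has edges of both colours.

Form $\ol Y$ from $\wt Y$ by collapsing each component of $\wt B$ to a vertex. Similarly, form $\ol\Gamma$ from $\wt\Gamma$ by collapsing each component of $\wt\Gamma|\wt B$. Since $\wt\Gamma$ is split over $\wt B$, the induced morphism $\ol\Gamma\to\ol Y$ is an immersion. For the same reason, a labelling of $\ol\Gamma$ which is injective on fibres yields one of $\wt\Gamma$, on assigning the identity to the edges of $\wt B$. It is therefore enough to prove that $\ol\Gamma$ is extendable.

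No point of $\ol\Gamma^{(2)}$ is incident with edges of both colours. Otherwise, $\wt\Gamma^{(2)}$ would have a point $(u,u')$ on a red edge and a point $(w,w')$ on a blue edge, with $u$ joined to $w$ and $u'$ joined to $w'$ over $\wt B$. By Lemma \ref{l:pairs}, their projections would lie in one component of $\Gamma^{(2)}$, which is impossible.

Further, each red component of $\ol\Gamma$ is mapped into $\ol Y$ injectively on edges, as it is obtained by collapsing a graph which embeds into $\wt Y$. So, if a red path in $\ol\Gamma$ projects to a path of measure zero, then it has measure zero itself, and it is closed by \eqref{eq:flow}. This means that $\ol\Gamma$ becomes split over the red subgraph after passing to the measure cover of $\ol Y$. The same holds for blue. Lemma \ref{l:two-colours} applies to this pullback, and so $\ol\Gamma$ is extendable by Lemma \ref{l:basic}.
\end{proof}

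\begin{proposition}\label{p:pairs}
If $\Gamma^{(2)}$ is extendable, then so is $\Gamma$.
\end{proposition}
\begin{proof}
By Lemma \ref{l:basic}, we may assume that $\Gamma^{(2)}$ is split. Call the image in $Y$ of a component of $\Gamma^{(2)}$ a \emph{strip}. If $N\geq 1$ bounds the size of the fibres of $\Gamma$, then each vertex lies in at most $N^2$ strips.

We first observe that $\Gamma$ is split over each strip. A closed path $\gamma$ in a strip lifts to a closed path in $\Gamma^{(2)}$, so it carries some point $v$ to itself. Suppose $\gamma$ carries a point $u\neq v$ to $u'$. Then it carries $(u,v)$ to $(u',v)$, and $u=u'$ because $\Gamma^{(2)}$ is split.

All this remains true after passing to a cover, and each new strip projects into an old one. By Lemma \ref{l:union} and induction on $m$, after passing $m$ times to the measure cover, $\Gamma$ is split over every union of at most $m+1$ strips with a common vertex. Taking $m=N^2$, we may assume that $Y$ has no loops and that
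\begin{equation}\label{eq:star}
\text{$\Gamma$ is split over the union of all the strips through any given vertex.}
\end{equation}

With $Y$ now fixed, we prove that $\Gamma|B\to B$ is extendable for every subgraph $B\subseteq Y$, by induction on the number of edges of $B$. If $B$ has at most one edge, then $\Gamma$ is split over $B$. Otherwise, pick an edge $a$ of $B$. If every other edge of $B$ lies in a common strip with $a$, then $\Gamma$ is split over $B$ by \eqref{eq:star}. If not, $B$ has an edge $b\neq a$ such that no component of $\Gamma^{(2)}$ has edges over both $a$ and $b$. The restrictions of $\Gamma$ to $B\setminus\{a\}$ and $B\setminus\{b\}$ are extendable by the inductive hypothesis, so $\Gamma|B$ is extendable by Lemma \ref{l:two-edges}. The case $B=Y$ is the statement.
\end{proof}

Our main result now follows by applying the previous proposition to sets of points of decreasing size.

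\begin{theorem}\label{t:main}
Let $\V$ be an extension-closed pseudovariety of groups containing cyclic groups of two distinct prime orders. An immersion of finite graphs is extendable if, and only if, it is pure.

In particular, a family of partial bijections of a finite set extends to permutations of a finite superset generating a group in $\V$ if, and only if, all the permutation groups which the family induces on subsets belong to $\V$.
\end{theorem}
\begin{proof}
We noted after Definition \ref{d:pure} that extendable immersions are pure. Conversely, let $\Gamma\to Y$ be pure. For $j\geq1$, let $\Gamma^{[j]}\to Y$ be the immersion whose points are the $j$-element subsets of the fibres of $\Gamma$, and whose edges are the $j$-element sets of lifts of a common edge. We show by downward induction on $j$ that $\Gamma^{[j]}$ is extendable. For large $j$ it is empty.

Suppose $\Gamma^{[k]}$ is extendable for all $k>j$, and let $\Delta$ be a component of $(\Gamma^{[j]})^{(2)}$. The points of $\Delta$ are pairs $(J,J')$ of distinct $j$-element sets. So $(J,J')\mapsto J\cup J'$ defines a morphism from $\Delta$ to a component $\Delta'$ of $\Gamma^{[k]}$, for some $k>j$. This morphism is a cover, because an edge which carries all the points of $J\cup J'$ also carries the pair $(J,J')$.

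A closed path of $\Delta'$ at $J\cup J'$ acts on the fibre of $\Delta$ through the permutation which it induces on $J\cup J'$. Hence the monodromy group of $\Delta\to\Delta'$ is a quotient of the holonomy group of $J\cup J'$, and it belongs to $\V$. By item 3 of Lemma \ref{l:basic}, $\Delta\to Y$ is extendable. Thus $(\Gamma^{[j]})^{(2)}$ is extendable, and so is $\Gamma^{[j]}$ by Proposition \ref{p:pairs}.

Since $\Gamma^{[1]}=\Gamma$, this proves the first statement. The second is the special case described in Example \ref{ex:rose}.
\end{proof}

\section{Closed subgroups, tournaments and modular quantifiers}\label{s:applications}
\subsection{Closures of finitely generated subgroups}
Let $F$ be a free group of finite rank, regarded as the fundamental group of a graph $Y$ with one vertex. A connected immersion into $Y$ with a base point determines a finitely generated subgroup of $F$, namely its fundamental group. Every finitely generated subgroup $H$ arises in this way from its \emph{Stallings graph} $\Gamma_H$. This is a finite subgraph of the (possibly infinite) graph of right cosets of $H$, and it can be computed from generators of $H$ \cite{Stallings}. The open subgroups for the pro-$\V$ topology are those given by connected $\V$-covers. Condition 2 below is an analogue of the correspondence, due to Birget, Margolis, Meakin and Weil \cite{BMMW}, between closure under roots and triviality of the holonomy groups.

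\begin{theorem}\label{t:closed}
For a finitely generated subgroup $H$ of $F$, the following are equivalent.
\begin{enumerate}
\item $H$ is closed in the pro-$\V$ topology.
\item Whenever $U\leq F$ and $U\cap H$ has finite index in $U$, the group of permutations induced by $U$ on the cosets of $U\cap H$ in $U$ belongs to $\V$.
\item $\Gamma_H$ is pure.
\end{enumerate}
If membership in $\V$ is decidable, then a finite generating set for the closure of any finitely generated subgroup can be computed. In particular, this holds for the prosolvable topology.
\end{theorem}
\begin{proof}
$1\Rightarrow 2$. Choose representatives for the finitely many non-trivial cosets of $U\cap H$ in $U$. As $H$ is closed, there is an open normal subgroup $N$ such that $HN$ contains none of them. Then $U\cap N\subseteq U\cap H$, so the induced permutation group is a quotient of $U/(U\cap N)\in\V$.

$2\Rightarrow 3$. Let $J$ be a set of points of $\Gamma_H$, viewed as cosets of $H$, and let $U$ be its setwise stabiliser in $F$. For $Hg\in J$, condition 2 applied to $gUg^{-1}$ shows that $U$ induces a group in $\V$ on the orbit of $Hg$. The holonomy group of $J$ embeds into the product of these groups.

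$3\Rightarrow 1$. We show that the fundamental group $H$ of any pure connected immersion is closed. By Theorem \ref{t:main}, the immersion is a subgraph of a connected $\V$-cover. So $H$ is a free factor of an open subgroup $U$, and thus the set of fixed points of a retraction $U\to H\subseteq U$. Since $\V$ is extension-closed, the topology induced on $U$ is its own pro-$\V$ topology, for which every endomorphism is continuous. This topology is Hausdorff, because free groups are residually $q$-groups. Hence $H$ is closed in $U$, and so in $F$.

For the last statement we argue as in \cite{MSW}. Consider the finitely many quotients of $\Gamma_H$ which are pure immersions into $Y$. Their fundamental groups are closed and contain $H$. Moreover, every open subgroup $U\supseteq H$ contains one of these groups, namely that of the image of $\Gamma_H$ in the cover corresponding to $U$. Therefore, their intersection is the closure of $H$. Purity is decidable, since the holonomy groups can be read off the finite monoid generated by the partial bijections and their inverses. Finally, generators for an intersection of finitely generated subgroups can be computed from a fibre product \cite{Stallings}.
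\end{proof}

For a set of primes $\pi$, a \emph{$\pi$-group} is a finite group whose order has all its prime factors in $\pi$.

\begin{corollary}\label{c:roots}
Let $\pi$ contain at least two primes. A finitely generated subgroup $H$ of $F$ is closed in the topology given by the $\pi$-groups if, and only if, $g^\ell\in H$ implies $g\in H$ for all $g\in F$ and all primes $\ell\notin\pi$.
\end{corollary}
\begin{proof}
If $g^\ell\in H$ and $g\notin H$, then $U=\langle g\rangle$ violates condition 2 of Theorem \ref{t:closed}. Conversely, suppose some $U$ violates this condition. By Cauchy's theorem, an element $x\in U$ acts on the cosets with prime order $\ell\notin\pi$, so it moves some coset $Hk$ in a cycle of length $\ell$. Then $g=kxk^{-1}$ satisfies $g^\ell\in H$ and $g\notin H$.
\end{proof}

\subsection{The case of groups of odd order: tournaments}
A \emph{tournament} is a set with an irreflexive binary relation which contains exactly one of $(t,t')$ and $(t',t)$ whenever $t\neq t'$. The pairs in the relation are called \emph{arcs}. A \emph{partial automorphism} is an isomorphism between two subtournaments. The next theorem follows from Corollary \ref{c:roots} and the equivalence proved in \cite{HL}, but a direct derivation is short.

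\begin{theorem}\label{t:tournaments}
Every finite tournament $T$ is a subtournament of a finite tournament $T'$ such that every partial automorphism of $T$ extends to an automorphism of $T'$.
\end{theorem}
\begin{proof}
Let $\V$ be the pseudovariety of groups of odd order, and let $\Gamma\to Y$ be the immersion given by all the partial automorphisms of $T$, as in Example \ref{ex:rose}. An automorphism of a tournament cannot exchange two elements, so every holonomy group has odd order. By Theorem \ref{t:main} and Lemma \ref{l:basic}, $\Gamma$ becomes split over a $\V$-cover $Y'$.

Choose a connected regular $\V$-cover of $Y$ which maps to the measure cover of $Y'$. It is the Cayley graph of a group $D$ of odd order, with a generator $d_f$ for each partial automorphism $f$. The pullback of $\Gamma$ has points $(t,d)\in T\times D$, and edges from $(t,d)$ to $(f(t),dd_f)$. Let $T'$ be its set of components, on which $D$ acts by left multiplication. Since the pullback is split, we may identify $t\in T$ with the component of $(t,1)$. Then $d_f^{-1}$ extends $f$.

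Suppose an element of $D$ sends a pair $(t_1,t_2)$ of elements of $T$ to another such pair $(t_3,t_4)$. By Lemma \ref{l:pairs}, applied over $Y'$, a single composite of partial automorphisms sends the first pair to the second. Hence no $D$-orbit of pairs contains both an arc of $T$ and the reverse of an arc of $T$. Also, no orbit of pairs of distinct elements of $T'$ is its own reverse, because $|D|$ is odd. From each pair of mutually reverse orbits we can thus select one, in such a way that all the arcs of $T$ are selected. This makes $T'$ a $D$-invariant tournament which contains $T$.
\end{proof}

\subsection{The case of solvable groups: logic on words}
We consider sentences which speak of the positions of a word through the order relation and the letter predicates. The \emph{modular quantifier} $\exists^{r\bmod n}x$ asserts that the number of witnesses is congruent to $r$ modulo $n$, and a \emph{modular sentence} is one all of whose quantifiers are modular. We regard words over a finite alphabet $\Sigma$ as elements of the free group $F$ on $\Sigma$. We write $\Sol$ for the pseudovariety of finite solvable groups, and $\ol X$ for the prosolvable closure of $X\subseteq F$. The following known results will be used.
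\begin{enumerate}
\item[(a)] A product of finitely many finitely generated closed subgroups of $F$ is closed. This is the Ribes--Zalesskii theorem for extension-closed pseudovarieties \cite{RZ}, see also \cite{AS}.
\item[(b)] A language is definable by a modular sentence if, and only if, it is recognised by a finite solvable group \cite{STT}.
\item[(c)] A language is definable by a sentence with two variables, using ordinary and modular quantifiers, if, and only if, its syntactic monoid belongs to the semidirect product $\DA*\Sol$ \cite{ST}. Here $\DA$ is the pseudovariety of finite monoids satisfying $(xy)^\omega x(xy)^\omega=(xy)^\omega$.
\item[(d)] Let $\eta\colon\Sigma^*\to M$ be a morphism onto a finite monoid. Then $M\in\DA*\Sol$ if, and only if, its \emph{solvable kernel} $\{m\in M\mid 1\in\ol{\eta^{-1}(m)}\}$ belongs to $\DA$. This combines the locality of $\DA$ \cite{Almeida}, the derived category theorem \cite{Tilson}, and the topological description of kernels \cite{HMPR,RZ}.
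\end{enumerate}

\begin{lemma}\label{l:rational}
Membership in the prosolvable closure of a given rational subset of $F$ is decidable.
\end{lemma}
\begin{proof}
We follow Pin and Reutenauer \cite{PR}. By induction on a rational expression for $X$, we compute $\ol X$ as a finite union of sets $gH_1\cdots H_n$, where $n\geq 0$ and the $H_i$ are finitely generated closed subgroups. Any such union is closed by (a). Finite sets and unions present no difficulty.

The product $\ol X_1\,\ol X_2$ can be brought into the required form by conjugating the subgroups. It is closed, and it lies between $X_1X_2$ and $\ol{X_1X_2}$, so it equals the latter.

Finally, a closed submonoid of $F$ is a subgroup, because $g^{n!-1}$ converges to $g^{-1}$. So $\ol{X^*}$ is the closure of the subgroup generated by $\ol X$. This subgroup is generated by the finitely many elements $g$ and subgroups $H_i$ occurring in $\ol X$, and its closure is computable by Theorem \ref{t:closed}.

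Thus $\ol X$ is an effectively given rational subset of $F$, and membership in such subsets is decidable \cite{Benois}.
\end{proof}

\begin{theorem}\label{t:logic}
The solvable kernel of a finite monoid is computable, and the following problems are decidable.
\begin{enumerate}
\item Given regular languages $L_1$ and $L_2$, is there a modular sentence which holds on all the words of $L_1$ and on none of the words of $L_2$?
\item Given a regular language, is it definable by a sentence with two variables, using ordinary and modular quantifiers?
\end{enumerate}
\end{theorem}
\begin{proof}
By (b), a separating sentence exists if, and only if, $L_1$ and $L_2$ have disjoint images under some homomorphism from $F$ to a finite solvable group. This says that $1\notin\ol{L_1L_2^{-1}}$, which is decidable by Lemma \ref{l:rational}. The same lemma computes the solvable kernel, and the second problem is then decidable by (c) and (d).
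\end{proof}

\begin{remark}
The extensions built in the proof of Theorem \ref{t:main} are very large, and we do not know how small they can be made. The algorithms above never construct them: the only finite groups which they test for membership in $\V$ are holonomy groups.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AGM} I.~Agol, D.~Groves, J.~F.~Manning, Residual finiteness, QCERF and fillings of hyperbolic groups, Geom.\ Topol.\ 13 (2009).
\bibitem{Almeida} J.~Almeida, A syntactical proof of locality of DA, Internat.\ J.\ Algebra Comput.\ 6 (1996).
\bibitem{AS} K.~Auinger, B.~Steinberg, A constructive version of the Ribes--Zalesskii product theorem, Math.\ Z.\ 250 (2005).
\bibitem{Benois} M.~Benois, Parties rationnelles du groupe libre, C.\ R.\ Acad.\ Sci.\ Paris S\'er.\ A 269 (1969).
\bibitem{BMMW} J.-C.~Birget, S.~Margolis, J.~Meakin, P.~Weil, PSPACE-complete problems for subgroups of free groups and inverse finite automata, Theoret.\ Comput.\ Sci.\ 242 (2000).
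\bibitem{GPR} M.~Gehrke, D.~Petri\c{s}an, L.~Reggio, Quantifiers on languages and codensity monads, in: Proceedings of LICS 2017.
\bibitem{Hall} M.~Hall, Jr., Coset representations in free groups, Trans.\ Amer.\ Math.\ Soc.\ 67 (1949).
\bibitem{HMPR} K.~Henckell, S.~Margolis, J.-\'E.~Pin, J.~Rhodes, Ash's type II theorem, profinite topology and Malcev products, Part I, Internat.\ J.\ Algebra Comput.\ 1 (1991).
\bibitem{HL} B.~Herwig, D.~Lascar, Extending partial automorphisms and the profinite topology on free groups, Trans.\ Amer.\ Math.\ Soc.\ 352 (2000).
\bibitem{Hrushovski} E.~Hrushovski, Extending partial isomorphisms of graphs, Combinatorica 12 (1992).
\bibitem{HPSW} J.~Huang, M.~Pawliuk, M.~Sabok, D.~T.~Wise, The Hrushovski property for hypertournaments and profinite topologies, J.\ London Math.\ Soc.\ 100 (2019).
\bibitem{MSW} S.~Margolis, M.~Sapir, P.~Weil, Closed subgroups in pro-$\mathbf{V}$ topologies and the extension problem for inverse automata, Internat.\ J.\ Algebra Comput.\ 11 (2001).
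\bibitem{MST} C.~Marion, P.~V.~Silva, G.~Tracey, The pro-supersolvable topology on a free group: deciding denseness, J.\ Algebra (2024).
\bibitem{PR} J.-\'E.~Pin, C.~Reutenauer, A conjecture on the Hall topology for the free group, Bull.\ London Math.\ Soc.\ 23 (1991).
\bibitem{Reggio} L.~Reggio, Codensity, profiniteness and algebras of semiring-valued measures, J.\ Pure Appl.\ Algebra 224 (2020).
\bibitem{RZ} L.~Ribes, P.~A.~Zalesskii, The pro-$p$ topology of a free group and algorithmic problems in semigroups, Internat.\ J.\ Algebra Comput.\ 4 (1994).
\bibitem{Stallings} J.~R.~Stallings, Topology of finite graphs, Invent.\ Math.\ 71 (1983).
\bibitem{ST} H.~Straubing, D.~Th\'erien, Regular languages defined by generalized first-order formulas with a bounded number of bound variables, Theory Comput.\ Syst.\ 36 (2003).
\bibitem{STT} H.~Straubing, D.~Th\'erien, W.~Thomas, Regular languages defined with generalized quantifiers, Inform.\ and Comput.\ 118 (1995).
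\bibitem{Tilson} B.~Tilson, Categories as algebra: an essential ingredient in the theory of monoids, J.\ Pure Appl.\ Algebra 48 (1987).
\bibitem{Wise} D.~T.~Wise, The Structure of Groups with a Quasiconvex Hierarchy, Ann.\ of Math.\ Stud.\ 209, Princeton University Press, 2021.
\end{thebibliography}

\end{document}
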